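# The sharp form of the Ledermann–Neumann theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ledermann and Neumann proved in 1956 that large finite groups have many automorphisms. We determine how many. The least number of automorphisms of a group of order $p^n$ is $p^{\Theta(n^{3/4})}$, with absolute implied constants. The largest order of a finite group with at most $N$ automorphisms is $N^{\frac12\log_3N+O(1)}$. We also find exactly the largest power of $p$ that can divide $|G|$ when $|\operatorname{Aut}G|_p\le p^h$, for odd $p$ and $h\ge3$, and for $p=2$ and $h\ge600$. The main new tool is a bound for subgroups of Schur multipliers in terms of their rank. Finally, we construct infinitely many groups whose automorphism orbits have length at most $4$, solving a problem of Bors.

## 1. Introduction

All groups are finite, apart from the coefficient groups $\mathbb Z$ and $\mathbb Q/\mathbb Z$. Let $\nu_p(G)$ be the exponent of the prime $p$ in $|G|$.

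Ledermann and Neumann [LN] proved that $|G|$ is bounded in terms of $|\operatorname{Aut}G|$, and that $\nu_p(G)$ is bounded in terms of $\nu_p(\operatorname{Aut}G)$. The quantitative problem is to determine the following functions:
$$
\begin{aligned}
m_p(n)&=\min\{\log_p|\operatorname{Aut}G| : |G|=p^n\},\\
L_p(h)&=\max\{\nu_p(G) : \nu_p(\operatorname{Aut}G)\le h\},\\
F(N)&=\max\{|G| : |\operatorname{Aut}G|\le N\}.
\end{aligned}
$$

### Previous results

Green [Gr] proved in 1956 that $L_p(h)\le\frac12h^2+O(h)$. Howarth [Ho] and Hyde [Hy] improved the lower-order terms. These results give
$$m_p(n)\ge\sqrt{2n}-O(1),\qquad F(N)\le N^{\frac12\log_2N+O(1)}.$$
To our knowledge the leading terms have not been improved since; see also [GJ, §4].

For a long time much more was expected. It was conjectured that $|G|$ divides $|\operatorname{Aut}G|$ for nonabelian $p$-groups, and that $|\operatorname{Aut}G|\ge\varphi(|G|)$ for all groups. Bray and Wilson [BW] disproved the second conjecture. González-Sánchez and Jaikin-Zapirain [GJ] disproved the first by showing that $\liminf m_p(n)/n\le40/41$.

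They asked whether $|\operatorname{Aut}G|\ge\varphi(|G|)^\alpha$ holds for some absolute $\alpha>0$ (Kourovka Notebook, Problem 20.26). Gan, Omirov and Ruan [GOR, Theorem 1.3] recently answered this negatively. In our notation, they proved that $\liminf m_p(n)/n=0$ for $p\ge7$. These results leave the order of growth of $m_p$, $L_p$ and $\log F$ undetermined.

### New results

**Theorem A.** *There is an absolute constant $C$ such that, for every prime $p$ and every $n\ge2$:*

1. *every group $G$ of order $p^n$ satisfies $\nu_p(\operatorname{Aut}G)\ge\frac14n^{3/4}$;*
2. *some group $G$ of order $p^n$ satisfies $|\operatorname{Aut}G|\le p^{Cn^{3/4}}$.*

*In particular, $m_p(n)=\Theta(n^{3/4})$, uniformly in $p$.*

**Theorem B.**

1. *If $p$ is odd and $h\ge3$, then $L_p(h)=\binom{h+1}2$.*
2. *If $h\ge600$, then $L_2(h)=\lfloor h/2\rfloor^2+2\lfloor h/2\rfloor$.*

For odd $p$, the upper bound is only a small refinement of the classical ones. The new point is that it is attained. For $p=2$, the classical bound is too large by an asymptotic factor of two. We have not optimized the number $600$.

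**Theorem C.** *$F(N)=N^{\frac12\log_3N+O(1)}$. The lower bound is achieved by supersoluble groups.*

Theorems A(1) and B(2) rest on the following quantitative form of Schur's theorem on groups with small central quotient.

**Theorem D.** *If $G'\cap Z(G)$ can be generated by $r$ elements, then*
$$|G'\cap Z(G)|\le|G:Z(G)|^{6\sqrt r}.$$

This is sharp up to the constant $6$. Indeed, for odd $p$, the free $d$-generator group of class two and exponent $p$ has $r=\binom d2$ and $|G'|=|G:Z(G)|^{(d-1)/2}$.

Bors [Bo] studied the analogue of the Ledermann–Neumann theorem for the lengths of the orbits of $\operatorname{Aut}G$ on $G$. He showed that only seven groups have all orbits of length at most $3$, whereas infinitely many have all orbits of length at most $8$. He asked for the threshold, and whether groups as in the next theorem exist.

**Theorem E.** *There are infinitely many $2$-groups with centre of order $4$ all of whose automorphisms are central. Hence $3$ is the largest $c$ for which only finitely many groups have all automorphism orbits of length at most $c$.*

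The classification of finite simple groups enters only through Proposition 5.3, and so only in the upper bounds of Theorems B(2) and C.

## 2. Preliminaries

We write $\nu=\nu_p$ when $p$ is understood, $d(G)$ for the minimal number of generators of $G$, and $A_p$ for the $p$-part of an abelian group $A$. Every quotient of an abelian group is isomorphic to a subgroup of it, and conversely.

Let $M(Q)=H_2(Q,\mathbb Z)\cong H^2(Q,\mathbb Q/\mathbb Z)$ be the Schur multiplier. We use the following standard facts; see [Ka].

**(M1)** $G'\cap Z(G)$ is a quotient of $M(G/Z(G))$. If $S$ is a Sylow $p$-subgroup of $Q$, then $M(Q)_p$ embeds in $M(S)$.

**(M2)** (Ganea) If $N\le Z(Q)$, there is an exact sequence
$$N\otimes Q/Q'\to M(Q)\to M(Q/N)\to N\to Q/Q'.$$

**(M3)** If $|S|=p^n$, then $\nu(M(S))\le\binom n2$ and $\nu(M(S))\le n\,d(S)$. The first bound is Green's. The second follows from (M2) by induction.

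### Central automorphisms

Let $Z\le Z(G)$. If $\alpha\in\operatorname{Aut}G$ satisfies $g^{-1}\alpha(g)\in Z$ for all $g$, then $g\mapsto g^{-1}\alpha(g)$ is a homomorphism. So there are at most $|\operatorname{Hom}(G,Z)|$ such automorphisms. For $Z=Z(G)$ they are called *central*.

Call $G$ *purely nonabelian* if it has no nontrivial abelian direct factor. Adney and Yen [AY, Theorem 1] proved that for such $G$ the above correspondence is a bijection from the central automorphisms onto $\operatorname{Hom}(G,Z(G))$. We also use Hilton's bound [Hi]: $\nu(\operatorname{Aut}D)\ge\nu(D)-1$ for abelian $D$.

Given $G$ and $p$, put
$$
\begin{gathered}
h=\nu(\operatorname{Aut}G),\qquad w=\nu(G/Z(G)),\qquad Z=Z(G)_p,\\
X=Z\cap G',\qquad A=(G/G')_p,\qquad B=ZG'/G'\le A.
\end{gathered}\tag{1}
$$
Then $w\le h$ and $\nu(G)=w+\nu(X)+\nu(B)$.

**Lemma 2.1.** *With this notation:*

*(a) $d(A)\,d(X)\le h$.*

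*(b) If $G$ is purely nonabelian, then $\nu(B)\le\nu(\operatorname{Hom}(A,Z))\le h$.*

*(c) In all cases, $\nu(G)\le2h+1+\nu(X)$.*

*Proof.* (a) Every $f\in\operatorname{Hom}(G,X)$ kills $X$. So the maps $g\mapsto gf(g)$ form a group of automorphisms isomorphic to $\operatorname{Hom}(A,X)$. This is a $p$-group of order at least $p^{d(A)d(X)}$.

(b) The group $B$ is isomorphic to a quotient of $A$ and to a subgroup of $Z$. Hence $|B|\le|\operatorname{End}B|\le|\operatorname{Hom}(A,Z)|$. The last group is the $p$-part of $\operatorname{Hom}(G,Z(G))$, so the Adney–Yen theorem gives the second inequality.

(c) Write $G=D\times H$, with $D$ abelian and $H$ purely nonabelian. By (b), $\nu(H)\le2\nu(\operatorname{Aut}H)+\nu(X)$. Add Hilton's bound and use $\operatorname{Aut}D\times\operatorname{Aut}H\le\operatorname{Aut}G$. ∎

### Groups of class two

For a biadditive map $\beta:V\times V\to Z$ of abelian groups, let $P(\beta)$ be the set $V\times Z$ with multiplication
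$$(v,z)(v',z')=(v+v',\,z+z'+\beta(v,v')).$$
This is a central extension of $V$ by $Z$, with commutator map $\beta(v,v')-\beta(v',v)$. A group of automorphisms of $V$ preserving $\beta$ acts on $P(\beta)$ by $s(v,z)=(sv,z)$.

## 3. Proofs of Theorems D and A(1)

We first show that the multiplier of a $p$-group is detected, up to a subgroup of small exponent, on a subgroup with few generators. The passage from two-generator subgroups to the whole group is in the spirit of Moravec's work [Mo] on exponents of multipliers. Here it is carried out relative to a greedily chosen subgroup.

**Proposition 3.1.** *Let $|S|=p^n$, and let $j\ge0$ be an integer. There is a subgroup $H\le S$ with $d(H)\le4n/(j+1)$ such that $p^{2j}$ annihilates the kernel of*
$$\operatorname{res}:H^2(S,\mathbb Q/\mathbb Z)\to H^2(H,\mathbb Q/\mathbb Z).$$

*Proof.* Start with $H=1$. As long as some subgroup $K=\langle H,x,y\rangle$ satisfies $|K||K'|>p^j|H||H'|$, replace $H$ by $K$. Each step multiplies $|H||H'|$ by at least $p^{j+1}$, and this quantity never exceeds $p^{2n}$. So the process stops after at most $2n/(j+1)$ steps.

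The resulting subgroup has $d(H)\le4n/(j+1)$. Putting $\mathcal K=\{\langle H,x,y\rangle:x,y\in S\}$, we have
$$|K:H|\,|K':H'|\ \text{ divides }\ p^j\qquad\text{for all }K\in\mathcal K.\tag{2}$$

Let $c$ be a cocycle whose class lies in the kernel of restriction. After subtracting a coboundary, we may assume that $c$ vanishes on $H\times H$. For a function $u$ with values in $\mathbb Q/\mathbb Z$, write $\delta u(x,y)=u(x)+u(y)-u(xy)$.

*Step 1: for each $K\in\mathcal K$ there is a function $u_K$ on $K$ with $u_K|_H=0$ and $\delta u_K=p^jc|_{K\times K}$.*

Restriction from $K$ to $H$ followed by corestriction is multiplication by $|K:H|$. Hence $|K:H|\,c|_{K\times K}=\delta u$ for some function $u$ on $K$. Since $c$ vanishes on $H\times H$, the function $u|_H$ is a homomorphism.

The order of $(H\cap K')/H'$ divides $|K':H'|$. So the homomorphism $|K':H'|\,u|_H$ kills $H\cap K'$ and defines a homomorphism on $HK'/K'$. As $\mathbb Q/\mathbb Z$ is divisible, it extends to a homomorphism $\chi:K\to\mathbb Q/\mathbb Z$.

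The function $|K':H'|\,u-\chi$ vanishes on $H$ and has coboundary $|K:H||K':H'|\,c|_{K\times K}$. By (2), a suitable integer multiple of it is the required $u_K$.

*Step 2: the functions $p^ju_K$ agree on overlaps.*

Let $K_1,K_2\in\mathcal K$. On $K_1\cap K_2$, the difference $u_{K_1}-u_{K_2}$ has zero coboundary, so it is a homomorphism. It kills $H$, so the order of its image divides $|K_1\cap K_2:H|$. This index divides $p^j$ by (2).

Thus there is a single function $f$ on $S$ with $f|_K=p^ju_K$ for every $K\in\mathcal K$. Any two elements of $S$ lie in a common member of $\mathcal K$. Therefore $\delta f=p^{2j}c$ on all of $S\times S$. ∎

**Corollary 3.2.** *If $|S|=p^n$ and $X\le M(S)$ has $d(X)\le r$, then $\nu(X)\le6n\sqrt r$.*

*Proof.* Assume $r\ge1$, and regard $X$ as a subgroup of $H^2(S,\mathbb Q/\mathbb Z)$. Take $H$ as in Proposition 3.1. The kernel of restriction on $X$ has order at most $p^{2jr}$. By (M3), the image has order at most $p^{n\,d(H)}$. Hence
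$$\nu(X)\le2jr+\frac{4n^2}{j+1}.$$
With $j=\lfloor n\sqrt{2/r}\rfloor$, the right side is at most $4\sqrt2\,n\sqrt r$. ∎

**Proof of Theorem D.** By (M1), the $p$-part of $G'\cap Z(G)$ embeds in the multiplier of a Sylow $p$-subgroup of $G/Z(G)$. Apply Corollary 3.2 and multiply over all $p$. ∎

**Proof of Theorem A(1).** Let $|G|=p^n$ and use notation (1). Put $d=d(G)=d(A)$ and $r=d(X)$. By (M1), (M3), Corollary 3.2 and Lemma 2.1(a),
$$\nu(X)\le hd,\qquad \nu(X)\le6h\sqrt r,\qquad dr\le h.$$
Multiplying the first inequality by the square of the second gives
$$\nu(X)^3\le36h^3dr\le36h^4.$$
Lemma 2.1(c) now yields $n\le2h+1+36^{1/3}h^{4/3}$. Since $n\ge2$, this forces $h\ge1$. Therefore
$$n\le(3+36^{1/3})h^{4/3}\le(4h)^{4/3}.\qquad∎$$

## 4. Proof of Theorem A(2)

As in [GJ], the examples come from $p$-adic analytic groups by reduction modulo a high power of $p$. We need estimates that are uniform in the dimension. We obtain them by a direct count.

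### The groups

Let $a\ge6$ and $k\ge10$. Put $R=\mathbb Z/p^k$, and let $W=R^2$ with its determinant form $\omega$. Let $V=W^a$, and let $Z_0=R^{\binom a2}$, with coordinates indexed by the pairs $i<j$. Choose any subgroup $Y\le p^{k-2}Z_0$, and put $Z=Z_0/Y$. Define $\beta:V\times V\to Z$ by
$$\beta(v,v')=\big(\omega(v_i,v'_j)\big)_{i<j}+Y.$$
The commutator map of $P=P(\beta)$ is
$$\gamma(v,v')=\big(\omega(v_i,v'_j)+\omega(v_j,v'_i)\big)_{i<j}+Y.\tag{3}$$
Hence $P'=Z$ and $d(P)=2a$.

Let $S$ be the kernel of $\mathrm{SL}_2(R)\to\mathrm{SL}_2(\mathbb Z/p^2)$, a group of order $p^{3k-6}$. It acts diagonally on $V$ and preserves $\beta$. Put
$$G=P\rtimes S.$$
Then $G$ is a $p$-group, $Z\le Z(G)$, and
$$\nu(G)=kD-6-\nu(Y),\qquad\text{where } D=\tbinom a2+2a+3.\tag{4}$$

**Lemma 4.1.** *We have $d(S)\le3$, $d(G)\le2a+3$ and $\nu(G/G')\le4a+14$.*

*Proof.* Write
$$e(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad f(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix},\qquad t(u)=\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix}.$$
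Then $S=f(p^2R)\,t(1+p^2R)\,e(p^2R)$ is a product of three cyclic groups. This gives the first two assertions.

Conjugation by $t(u)$ sends $e(x)$ to $e(u^2x)$ and $f(y)$ to $f(u^{-2}y)$. For $u=1+p^2$, the element $u^2-1$ divides $p^3$ in $R$. So $S'$ contains $e(p^5R)$ and $f(p^5R)$. The identity
$$e(x)f(y)=f(y/u)\,t(u)\,e(x/u),\qquad u=1+xy,$$
then shows that $S'$ contains $t(1+p^{10}R)$. Hence $\nu(S/S')\le3+8+3=14$. Finally, $Z\le G'$ and $[V,S]=p^2V$, which has index $p^{4a}$ in $V$. ∎

**Proposition 4.2.** *$\log_p|\operatorname{Aut}G|=O(ak+a^3)$, with an absolute implied constant.*

*Proof.* We bound the indices in a chain $\operatorname{Aut}G\ge\mathcal A_1\ge\mathcal A_2\ge\mathcal A_3\ge1$.

*Step 1.* Let $\pi:G\to S$ be the projection, and put $\mathcal A_1=\{\alpha:\pi\alpha=\pi\}$. This is a point stabilizer for the action of $\operatorname{Aut}G$ on $\operatorname{Hom}(G,S)$. So
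$$|\operatorname{Aut}G:\mathcal A_1|\le|S|^{d(G)}\le p^{3k(2a+3)}.$$

*Step 2.* An element $\alpha\in\mathcal A_1$ preserves $P=\ker\pi$ and $Z=P'$. It therefore induces an automorphism $T$ of $V$. Since $\alpha(s)\in Ps$ for all $s\in S$, the map $T$ commutes with $S$.

Write $T=(T_{il})$ as an $a\times a$ array of $2\times2$ blocks. Each block commutes with $e(p^2)$ and $f(p^2)$. Thus $T_{il}\equiv\tau_{il}I\pmod{p^{k-2}}$ for some scalars $\tau_{il}$.

Fix $l$, and let $x,y$ be the standard basis of the $l$-th copy of $W$. By (3), $\gamma(x,y)=0$, and hence $\gamma(Tx,Ty)=0$. Since $Y\le p^{k-2}Z_0$, this gives
$$2\tau_{il}\tau_{jl}\equiv0\pmod{p^{k-2}}\qquad(i\ne j).$$
As $T$ is invertible, some $\tau_{il}$ is a unit. All the other $\tau_{jl}$ then vanish modulo $p^{k-3}$.

So, modulo $p^{k-3}$, each block column of $T$ has exactly one nonzero block, and that block is scalar. There are at most $(ap^k)^a$ such reductions, and each has $p^{12a^2}$ lifts to a matrix over $R$. If $\mathcal A_2$ is the kernel of the action of $\mathcal A_1$ on $V$, it follows that
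$$|\mathcal A_1:\mathcal A_2|\le p^{ak+13a^2}.$$

*Step 3.* On $G/Z=V\rtimes S$, an element of $\mathcal A_2$ fixes $V$ pointwise and sends each of the three generators $s$ of $S$ into $Vs$. So the kernel $\mathcal A_3$ of the action of $\mathcal A_2$ on $G/Z$ satisfies
$$|\mathcal A_2:\mathcal A_3|\le|V|^3=p^{6ak}.$$

*Step 4.* Since $Z$ is central, Lemma 4.1 gives
$$|\mathcal A_3|\le|\operatorname{Hom}(G,Z)|\le|G/G'|^{d(Z)}\le p^{(4a+14)\binom a2}.$$

Multiplying the four estimates proves the proposition. ∎

**Proof of Theorem A(2).** If $n<6^4$, take $G$ cyclic. Then $\log_p|\operatorname{Aut}G|\le n\le6n^{3/4}$.

Otherwise put $a=\lfloor n^{1/4}\rfloor\ge6$ and $k=\lceil(n+6)/D\rceil$. Since $\binom a2\le D\le2\binom a2$, we have $k\ge a^2$, $k=O(a^2)$ and
$$0\le kD-6-n<2\tbinom a2=\nu(p^{k-2}Z_0).$$
Choose $Y$ of order $p^{kD-6-n}$. Then $|G|=p^n$ by (4). By Proposition 4.2, $\log_p|\operatorname{Aut}G|=O(a^3)=O(n^{3/4})$. ∎

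## 5. Proof of Theorem B

### Lower bounds

Put $\mu(Q)=\nu(Q)+\nu(M(Q))$.

**Proposition 5.1.** *If $p\nmid|Q/Q'|$, there is a group $G$ with $\nu(G)=\mu(Q)$ and $\nu(\operatorname{Aut}G)\le\nu(Q)$.*

*Proof.* A suitable quotient $E$ of a Schur cover of $Q$ has a central subgroup $Z\cong M(Q)_p$ with $Z\le E'$ and $E/Z\cong Q$. In particular, $\operatorname{Hom}(E,Z)=0$.

Choose a prime $q\nmid p|Q|$. Bryant and Kovács [BK] proved that every subgroup of $\mathrm{GL}_m(q)$, $m\ge2$, is the group induced by $\operatorname{Aut}N$ on $N/\Phi(N)$ for some $q$-group $N$. Choose $N$ so that this induced group is isomorphic to $Q$. The kernel of the action of $\operatorname{Aut}N$ on $N/\Phi(N)$ is a $q$-group. Hence $\nu(\operatorname{Aut}N)=\nu(Q)$. By the Schur–Zassenhaus theorem, $Q$ acts on $N$, and the action is faithful on $N/\Phi(N)$.

Let $G=N\rtimes E$, where $E$ acts through $Q$. Then $\nu(G)=\mu(Q)$. The normal Sylow subgroup $N$ is characteristic, and $C_G(N)\le NZ$.

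Suppose that $\alpha\in\operatorname{Aut}G$ is trivial on $N$. Then $g^{-1}\alpha(g)\in C_G(N)$ for all $g$. So the automorphism induced on $G/N\cong E$ is trivial modulo $Z$. Since $\operatorname{Hom}(E,Z)=0$, it is trivial. Thus $\alpha$ is trivial on both $N$ and $G/N$, so its order is a power of $q$.

The kernel of $\operatorname{Aut}G\to\operatorname{Aut}N$ is therefore a $q$-group, and $\nu(\operatorname{Aut}G)\le\nu(Q)$. ∎

If $V$ is an elementary abelian $p$-group and $p\nmid|T|$, then $M(V\rtimes T)_p\cong(\Lambda^2V)^T$. We apply this twice.

For odd $p$, take $Q=\mathbb F_p^h\rtimes\{\pm1\}$. Then $|Q/Q'|=2$, and $-1$ acts trivially on $\Lambda^2\mathbb F_p^h$. Hence
$$L_p(h)\ge h+\tbinom h2=\tbinom{h+1}2.\tag{5}$$

For $p=2$, put $a=\lfloor h/2\rfloor$, and take $V=\mathbb F_4^a$ and $Q=V\rtimes\mathbb F_4^\times$. Then $|Q/Q'|=3$. As an $\mathbb F_2$-linear map of $V$, a generator of $\mathbb F_4^\times$ has the two primitive cube roots of unity as eigenvalues, each with multiplicity $a$. So its fixed space on $\Lambda^2_{\mathbb F_2}V$ has dimension $a^2$. Hence
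$$L_2(h)\ge a^2+2a.\tag{6}$$

### An upper bound for every prime

**Proposition 5.2.** *For all $p$ and all $h\ge0$, we have $L_p(h)\le\max\{1,2h,\binom{h+1}2\}$.*

*Proof.* Put $\ell(h)=\max\{2h,\binom{h+1}2\}$, a strictly increasing function. Let $G$ be a group and use notation (1).

Suppose first that $G$ is purely nonabelian. We show that $\nu(G)\le\ell(h)$. By (M1), (M3) and Lemma 2.1(b),
$$\nu(G)\le\tbinom{w+1}2+\nu(B),\qquad\nu(B)\le h.$$
If $w<h$ or $B=1$, this gives $\nu(G)\le\binom{h+1}2$.

So assume that $w=h$ and $B\ne1$. Then $p\nmid|\operatorname{Out}G|$. Under the Adney–Yen bijection, the central automorphisms fixing $Z$ pointwise correspond to the homomorphisms killing $Z$. So the group induced on $Z$ by the central automorphisms has order
$$|\operatorname{Hom}(A,Z):\operatorname{Hom}(A/B,Z)|.$$
This is a power of $p$. It also divides $|\operatorname{Out}G|$, because inner automorphisms are trivial on $Z$. Hence every homomorphism $A\to Z$ kills $B$.

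If $\exp A\le\exp Z$, these homomorphisms would separate the points of $A$, contrary to $B\neq1$. So $\exp A>\exp Z$, which implies $|Z|\le|\operatorname{Hom}(A,Z)|\le p^h$. Therefore $\nu(G)=w+\nu(Z)\le2h$.

In general, write $G=D\times H$ with $D$ abelian and $H$ purely nonabelian. Put $j=\nu(D)$ and $h_0=\nu(\operatorname{Aut}H)$. We may assume $j\ge1$.

If $p\nmid|Z(H)|$, then $\nu(H)\le h_0$, and Hilton's bound gives $\nu(G)\le h+1\le\max\{1,2h\}$. If $p$ divides $|Z(H)|$, the subgroup
$$\operatorname{Hom}(D,Z(H))\rtimes(\operatorname{Aut}D\times\operatorname{Aut}H)\le\operatorname{Aut}G$$
shows that $h\ge1+(j-1)+h_0$. Hence $\nu(G)\le j+\ell(h_0)\le\ell(h)$. ∎

Together with (5), this proves **Theorem B(1)**.

### The prime 2

In this subsection $p=2$. We use two consequences of the classification of finite simple groups.

* If $U$ is a faithful irreducible $\mathbb F_2K$-module, then $\dim H^1(K,U)<\dim U$ (Aschbacher and Guralnick [AG]).
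* If $T$ is nonabelian simple, then $|M(T)|$ divides $|T|$. Indeed, the list of multipliers [At] gives $d(M(T))\le2$, and $(\exp M(T))^2$ divides $|T|$ by a theorem of Schur [Ka].

**Proposition 5.3.** *Suppose that $|Q/Q'|$ is odd. In a chief series of $Q$, let $s$ be the number of factors of order $4$, and let $u$ be the sum of $\nu(J)$ over the factors $J$ with $|J|\notin\{2,4\}$. Then*
$$\mu(Q)\le s^2+2s+\frac{u^2}6+3u.$$

*Proof.* We use induction on $|Q|$, the trivial group being clear. Let $N$ be a minimal normal subgroup, and let $\bar s,\bar u$ be the parameters of $\bar Q=Q/N$. It suffices to show that $\mu(Q)-\mu(\bar Q)$ is at most the increase in the claimed bound.

The Lyndon–Hochschild–Serre spectral sequence gives
$$\mu(Q)-\mu(\bar Q)\le\nu(N)+\nu(M(N)_Q)+\nu(H_1(\bar Q,N/N')),\tag{7}$$
where the subscript $Q$ denotes coinvariants. Three cases are immediate.

* If $|N|$ is odd, the right side of (7) is zero.
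* If $|N|=2$, then $N\le Z(Q)\cap Q'$ and $N\otimes Q/Q'=0$. By (M2), $|M(\bar Q)|=2|M(Q)|$, so $\mu(Q)=\mu(\bar Q)$.
* If $N=T^k$ with $T$ nonabelian simple, then $M(N)=M(T)^k$. The right side of (7) is at most $2\nu(N)$, while $u=\bar u+\nu(N)$.

It remains to treat the case where $N$ is elementary abelian of order $2^m$, with $m\ge2$. A homomorphism from an irreducible module is determined by its value on one nonzero vector. Therefore
$$\dim\operatorname{Hom}_Q(U,N^*)\le m\quad\text{for every irreducible module }U.\tag{8}$$

The dual of $M(N)_Q=(\Lambda^2N)_Q$ is the space of invariant alternating forms on $N$. By (8), its dimension is at most $m$. If $m=2$, its dimension is at most $1$.

The dual of $H_1(\bar Q,N)$ is $H^1(\bar Q,N^*)$. Let $K$ be the kernel of the action of $\bar Q$ on $N$. The inflation–restriction sequence gives
$$\dim H^1(\bar Q,N^*)\le\dim H^1(\bar Q/K,N^*)+\dim\operatorname{Hom}_{\bar Q}(K,N^*).$$
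Filter $K$ by a chief series of $\bar Q$ passing through $K$. Only factors of order $2^m$ admit nonzero equivariant homomorphisms to $N^*$. By (8), each contributes at most $m$ to the last term. That term is therefore at most $2\bar s$ if $m=2$, and at most $\bar u$ if $m\ge3$.

If $m=2$, then $\bar Q/K$ is an irreducible subgroup of $\mathrm{GL}_2(2)$ with abelianization of odd order. So it has order $3$, and $H^1(\bar Q/K,N^*)=0$. The right side of (7) is at most $2+1+2\bar s$. This equals $(s^2+2s)-(\bar s^2+2\bar s)$, since $s=\bar s+1$.

If $m\ge3$, the Aschbacher–Guralnick bound shows that the right side of (7) is at most $3m+\bar u$. Since $u=\bar u+m$, this is at most $3(u-\bar u)+(u^2-\bar u^2)/6$. ∎

**Proof of Theorem B(2).** Let $h\ge600$ and $\nu(\operatorname{Aut}G)\le h$. Put $a=\lfloor h/2\rfloor$, and note that
$$a^2+2a\ge\frac{h^2}4+\frac h2-\frac34.\tag{9}$$
By (6), it suffices to show that $\nu(G)\le a^2+2a$. Let $X$ be as in (1).

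Suppose that $|G/G'|$ is even. Then $d(X)\le h$ by Lemma 2.1(a). Corollary 3.2 and Lemma 2.1(c) give
$$\nu(G)\le2h+1+6h^{3/2}\le h^2/4,$$
where the last inequality uses $h\ge600$.

Suppose that $|G/G'|$ is odd, and put $Q=G/Z(G)$. Then $Z(G)_2\le G'$, so $\nu(G)\le\mu(Q)$ by (M1). The parameters of $Q$ in Proposition 5.3 satisfy $2s+u\le h$. If $u=0$, then $s\le a$ and we are done.

We cannot have $u=1$, because no nonabelian simple group has order congruent to $2$ modulo $4$. If $2\le u\le h$, convexity in $u$ gives
$$\mu(Q)\le\frac{(h-u)^2}4+(h-u)+\frac{u^2}6+3u\le\max\Big\{\frac{h^2}4+\frac{17}3,\ \frac{h^2}6+3h\Big\}.$$
By (9), this is less than $a^2+2a$. ∎

## 6. Proof of Theorem C

### The upper bound

Let $|\operatorname{Aut}G|\le N$. Put $h_p=\nu_p(\operatorname{Aut}G)$ and $x_p=h_p\log_3p$, so that $\sum_px_p\le\log_3N$.

Let $m$ be the product of the primes $p$ dividing $|G|$ for which $h_p=0$. For each such prime, a Sylow $p$-subgroup is central, and it has order $p$ by Proposition 5.2. Thus $G$ has a cyclic direct factor of order $m$. Hence $m\le2\varphi(m)^2\le2N^2$.

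Now let $h_p\ge1$. Proposition 5.2 and Theorem B(2) give, with an absolute constant $C_1$,
$$\nu_p(G)\le\tfrac12h_p^2+C_1h_p\quad(p\text{ odd}),\qquad\nu_2(G)\le\tfrac14h_2^2+C_1h_2.$$
Since $\log_3p\ge1$ for odd $p$ and $\log_32>\frac12$, in both cases $\nu_p(G)\log_3p\le\frac12x_p^2+C_1x_p$. Summing over $p$ gives
$$\log_3|G|\le\tfrac12(\log_3N)^2+O(\log N).$$

### The lower bound

Proposition 5.1 does not control the $p'$-part of the automorphism group, so we need another construction.

Let $d\ge8$. Let $V$ be the $d$-dimensional $\mathbb F_3$-space spanned by $e_0,\dots,e_d$, subject only to $e_0+\dots+e_d=0$. Put
$$R=\langle e_i\wedge e_{i+1}:0\le i<d\rangle\le\Lambda^2V.$$

**Lemma 6.1.** *The stabilizer $\Gamma$ of $R$ in $\mathrm{GL}(V)$ has order at most $2\cdot3^6$.*

*Proof.* Let $\rho=\sum c_i\,e_i\wedge e_{i+1}$, and suppose that $c_ic_j\ne0$ for some $j\ge i+2$. We show that $\rho$ is not decomposable.

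Since $d+1\ge9$, there is an index $l$ that is neither equal nor adjacent to any of $i,i+1,j,j+1$. Define a linear map $V\to\mathbb F_3^4$ by sending $e_i,e_{i+1},e_j,e_{j+1}$ to a basis $f_1,\dots,f_4$, sending $e_l$ to $-\sum f_k$, and sending the other spanning vectors to zero. The image of $\rho$ has the form
$$c_i\,f_1\wedge f_2+\varepsilon\,f_2\wedge f_3+c_j\,f_3\wedge f_4.$$
Its Pfaffian is $c_ic_j\ne0$, so $\rho$ is not decomposable.

Call a two-dimensional subspace $\Pi\le V$ *special* if $\Lambda^2\Pi\le R$. For $1\le i\le d-1$, put $U_i=\langle e_{i-1},e_i,e_{i+1}\rangle$. By the preceding paragraph, the special planes are exactly those with $e_i\in\Pi\le U_i$ for some $1\le i\le d-1$.

For $1\le i\le d-1$, the vector $e_i$ lies in more than one special plane, and the union of these planes is $U_i$. A vector $v$ outside the lines $\langle e_1\rangle,\dots,\langle e_{d-1}\rangle$ lies in at most one special plane. Indeed, if $v\in U_i\cap U_j$ with $i<j$, then $j=i+1$ and $\langle v,e_i\rangle=\langle e_i,e_j\rangle=\langle v,e_j\rangle$.

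So $\Gamma$ permutes the pairs $(\langle e_i\rangle,U_i)$. Since $e_j\in U_i$ exactly when $|i-j|\le1$, it acts on them as a group of automorphisms of a path. Hence a subgroup of index at most $2$ fixes every pair.

An element $T$ of this subgroup satisfies $Te_0\in U_1$, $Te_d\in U_{d-1}$, and $Te_i=\lambda_ie_i$ for $1\le i\le d-1$. The relation $\sum\lambda_ie_i=-Te_0-Te_d$ shows that $Te_0$ and $Te_d$ determine $T$. This leaves at most $3^6$ possibilities. ∎

Let $Z=\Lambda^2V/R$ and $\beta(v,v')=v\wedge v'+R$. Put
$$G=P(\beta)\rtimes\langle\tau\rangle,$$
where $\tau$ is the involution acting as $-1$ on $V$. This group is supersoluble. Since $\dim R\le d$, we have $|G|\ge2\cdot3^{\binom d2}$.

The subgroups $G'=P(\beta)$ and $G''=Z$ are characteristic. The kernel of the commutator map $\Lambda^2V\to Z$ is $R$, so every automorphism of $G$ induces an element of $\Gamma$ on $V$. Once this element is given, there are at most $3^d$ choices for the image of $\tau Z$, and hence for the action on $G/Z$. That action determines the automorphism, because $Z$ is central and $\operatorname{Hom}(G,Z)=0$. Therefore
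$$|\operatorname{Aut}G|\le2\cdot3^{d+6}.$$

For large $N$, choose $d$ maximal with $2\cdot3^{d+6}\le N$. Then
$$\log_3F(N)\ge\tbinom d2=\tfrac12(\log_3N)^2-O(\log N).$$
This proves Theorem C. ∎

## 7. Proof of Theorem E

We use pairs of quadratic forms in the normal form of Dolgachev and Duncan [DD], who also studied their automorphisms. We give a direct proof of the rigidity we need. Its last step uses the differential equation from Niederreiter's factorization algorithm [Ni].

Let $2m+1\ge5$ be prime, and let $\Delta\in\mathbb F_2[t]$ be irreducible of degree $2m+1$. Write
$$\Delta=t\,a(t)^2+b(t)^2,\qquad a(t)=\sum_{i=0}^ma_it^i,\quad b(t)=\sum_{i=0}^mb_it^i.$$
Let $V$ be the $\mathbb F_2$-space with basis $x_0,\dots,x_m,y_1,\dots,y_m$ and corresponding coordinates $\xi_i,\eta_j$. Define
$$q_0=\sum_{i=0}^ma_i\xi_i^2+\sum_{j=1}^m\xi_{j-1}\eta_j,\qquad q_1=\sum_{i=0}^mb_i\xi_i^2+\sum_{j=1}^m\xi_j\eta_j.$$
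Choose a bilinear map $\beta:V\times V\to\mathbb F_2^2$ with $\beta(v,v)=q(v):=(q_0(v),q_1(v))$. Let $G=P(\beta)$, a group of order $2^{2m+3}$ with squaring map $q$.

Over $\overline{\mathbb F}_2$, for $(\lambda,\mu)\ne(0,0)$, the radical of the polar form of $\lambda q_0+\mu q_1$ is the line spanned by
$$x(\lambda,\mu)=\sum_{i=0}^m\lambda^i\mu^{m-i}x_i.$$
In particular, the polar forms of $q_0$ and $q_1$ have no common nonzero radical vector, so $Z(G)=\mathbb F_2^2$. The value of $\lambda q_0+\mu q_1$ at $x(\lambda,\mu)$ is the homogenization of $\Delta$. So the members of the pencil that vanish on their own radical line correspond exactly to the roots of $\Delta$.

An automorphism of $G$ induces $T\in\mathrm{GL}(V)$ and $\sigma\in\mathrm{GL}_2(2)$ with $q\circ T=\sigma\circ q$. We must show that $T=1$.

*Step 1: $\sigma=1$.* The transformation of the pencil induced by $\sigma$ permutes the roots of $\Delta$. It commutes with the Frobenius map, which is a $(2m+1)$-cycle on the roots. So it acts on them as a power of that cycle. Its order divides $6$, so it fixes every root. There are more than two roots, so $\sigma=1$.

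*Step 2: the form of $T$.* Now $T$ preserves $q_0$ and $q_1$, and hence every line $\langle x(\lambda,\mu)\rangle$. Any $m+1$ of these infinitely many lines are independent. So $T$ acts as a scalar on $U=\langle x_0,\dots,x_m\rangle$. As $T$ is defined over $\mathbb F_2$, this scalar is $1$.

The space $U$ is its own orthogonal complement for the polar form of $q_0$. It follows that
$$Ty_j=y_j+\sum_{i=0}^ms_{i,j}x_i$$
for some $s_{i,j}\in\mathbb F_2$. Both polar forms vanish on $(Ty_j,Ty_l)$. This gives $s_{l-1,j}=s_{j-1,l}$ and $s_{l,j}=s_{j,l}$ for $1\le j,l\le m$.

Hence $s_{i,j}=s_{j,i}=s_{i-1,j+1}$ whenever $i\ge1$ and $j<m$. So we can write $s_{i,j}=s_{i+j}$ for a sequence $s_1,\dots,s_{2m}$. The equations $q(Ty_j)=0$ become
$$s_{2j-1}=\sum_ia_is_{i+j},\qquad s_{2j}=\sum_ib_is_{i+j}\qquad(1\le j\le m).\tag{10}$$

*Step 3: the sequence is zero.* Let $E\le\mathbb F_2[t]$ be the space of polynomials of degree less than $2m$. Each $g\in E$ is uniquely of the form $g_0^2+tg_1^2$ with $\deg g_0,\deg g_1<m$. Define a linear map $\Theta:E\to E$ by $\Theta g=ag_0+bg_1$. The equations (10) say that the functional $t^{k-1}\mapsto s_k$ vanishes on the image of $1+\Theta$. So it suffices to show that $1+\Theta$ is injective.

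Suppose that $\Theta g=g$. Differentiation gives
$$(\Delta g)'=a^2g_0^2+b^2g_1^2=g^2,$$
so $\Delta$ divides $g(g+\Delta')$. But $\Delta$ is irreducible, and $\deg g<2m=\deg\Delta'<\deg\Delta$. Hence $g=0$.

Thus $T=1$, and every automorphism of $G$ is central. Every orbit therefore lies in a coset of $Z(G)$ and has length at most $4$. There are infinitely many choices of $m$. Together with [Bo, Theorem 1.1(1)], this proves Theorem E. ∎
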